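# Bounded periodic lattices for cubic units: McMullen's conjecture in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** McMullen conjectured that every $U\in \mathrm{GL}_N(\mathbb Z)$ of infinite order with irreducible characteristic polynomial has periodic orbits of arbitrarily large period in a fixed compact subset of the space of lattices. He proved this for $N=2$ and for $U$ conjugate to $U^{-1}$. We prove it for $N=3$, and for large classes of non-reversible matrices in higher dimensions. We deduce that every complex cubic field has infinitely many ideal classes with packing density bounded below, which settles the cubic case of a second conjecture of McMullen. The main tool is a spectral identity that comes from multiplying an odd number of involutions.

## 1. Introduction

### The problem and previous results

Let $\mathcal L_N=\mathrm{PGL}_N(\mathbb R)/\mathrm{GL}_N(\mathbb Z)$ be the space of lattices in $\mathbb R^N$ up to scaling. Say that $U$ has **property (P)** if some compact $U$-invariant subset of $\mathcal L_N$ contains periodic points of $U$ of arbitrarily large period.

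**Conjecture I** (McMullen [McM, Conjecture 1.7]). *Every $U\in\mathrm{GL}_N(\mathbb Z)$ of infinite order with irreducible characteristic polynomial has property (P).*

An *ideal class* of a number field $K$ is a full $\mathbb Z$-lattice $J\subset K$, up to multiplication by $K^\times$. It is thus an ideal class of some order in $K$. Its *packing density* is
$$\delta(J)=\frac{\min\{|N_{K/\mathbb Q}(a)|:0\ne a\in J\}}{|\operatorname{disc}J|^{1/2}}.$$

**Conjecture II** (McMullen [McM, §1]). *If the unit group of $K$ has rank one, then infinitely many ideal classes of $K$ satisfy $\delta(J)\ge\delta_K$, for some $\delta_K>0$.*

For real quadratic fields, both conjectures follow from the uniformly bounded periodic continued fractions of Wilson [Wi] and McMullen [McM]. See [Wo] for earlier work, and [Me, KKOS] for refinements. McMullen also treated the quartic fields arising from Bianchi groups. He proved Conjecture I whenever $U$ is *reversible*, meaning conjugate to $U^{-1}$ in $\mathrm{GL}_N(\mathbb Q)$.

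These are the best previous results I know of. An irreducible cubic polynomial is never reciprocal, so they cover no matrix with $N=3$ and no cubic field.

### New results

**Theorem 1.** *Conjecture I holds for $N=3$.*

**Theorem 2.** *Let $K\subset\mathbb R$ be a cubic field with one complex place.*

1. *Conjecture II holds for $K$. More precisely, there is $\delta_K>0$ such that, for large $D$, orders with $|\mathrm{disc}|\le D$ carry $\gg_K\log D$ ideal classes with $\delta(J)\ge\delta_K$.*
2. *There are $c_K>0$ and infinitely many $\mathbb Q$-bases $1,\alpha,\beta$ of $K$, with the points $(1:\alpha:\beta)$ pairwise inequivalent under $\mathrm{GL}_3(\mathbb Z)$, such that*
$$\max\big(\operatorname{dist}(q\alpha,\mathbb Z),\operatorname{dist}(q\beta,\mathbb Z)\big)\ge c_K\,q^{-1/2}\quad\text{for all integers }q\ge1.$$

Part 2 is the two-dimensional analogue of Wilson's theorem. Both theorems follow from the next one.

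**Theorem 3.** *Let $K/F$ be an extension of number fields of prime degree $p$ whose normal closure has cyclic or dihedral Galois group over $F$. (This is automatic for $p\le3$.) Let $\varepsilon\in\mathcal O_K^\times$ have no positive power in $F$, and let $U$ be multiplication by $\varepsilon$ on $V=K\otimes_{\mathbb Q}\mathbb R$.*

*Then there is a compact set of lattices in $V$ which, for every $n$ in a set of positive lower density, contains an entire periodic $U$-orbit of least period $n$ or $2n$. In particular, $U$ has property (P).*

**Corollary 4.** *Let $U\in\mathrm{GL}_N(\mathbb Z)$, $N\ge2$, have irreducible characteristic polynomial $f$. Suppose that no ratio of two distinct roots of $f$ is a root of unity. Put $K=\mathbb Q[t]/(f)$. Then $U$ has property (P) in each of the following cases:*

- *(a) $K$ has a subfield of index $2$ or $3$;*
- *(b) $K$ has a nontrivial automorphism, for example if $K/\mathbb Q$ is Galois;*
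- *(c) the Galois group of $f$ is dihedral.*

*With no hypothesis on the Galois group, $U^{\oplus r}$ has property (P), where $r$ is the degree over $K$ of the splitting field of $f$.*

Theorem 3 also contains McMullen's reversible case. It does not settle the conjectures in full. It misses Conjecture I when $N\geq4$ and the Galois group is $S_N$. It misses Conjecture II for totally complex quartic fields with no quadratic subfield.

All the results above are unconditional. Section 7 adds a separate, conditional result on McMullen's Arithmetic Chaos Conjecture.

### The idea

Our doubling identity resembles the following fact, on which Parkkonen and Paulin [PP, §2] build their count of strongly reversible geodesics. The product of two involutions translates along the common perpendicular of their fixed sets by exactly twice its length. Composing this translation with a reversing involution gives an involution again, whatever that length is.

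We want exact doubling for a closed orbit made of two long segments. Algebraically, we want fixed rational matrices $B,C$ such that $CU^nBU^n$ has the same spectrum as $U^{2n}$. For $N=2$, identities of this kind underlie [Wi, McM, Me].

For $N=3$ no involution reverses $U$, but involutions appear elsewhere. We choose $B$ and $C$ so that the eigenvalue equation becomes a recurrence in $\mathbb C^2$. Its transfer matrices are involutions with a common perpendicular, one for each eigenvalue of $U$. When their number is odd, their product is an involution for every value of the spectral parameter. This forces the doubling.

## 2. The doubling identity

Call a pair $(B,C)$ in $\mathrm{GL}_p(\mathbb C)$ a **doubling pair** if
$$\det(z-CXBX)=\prod_{k=1}^p(z-x_k^2)\qquad\text{for every }X=\operatorname{diag}(x_1,\dots,x_p).\tag{1}$$

For $p=2$, comparing traces and determinants shows that
$$B=\begin{pmatrix}1&b\\ b&1\end{pmatrix},\qquad C=\begin{pmatrix}1&c\\ -c&1\end{pmatrix},\qquad (1-b^2)(1+c^2)=1\tag{2}$$
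is a doubling pair.

**Lemma 5.** *Let $p$ be odd, and let $P$ be the cyclic shift $(Pv)_k=v_{k+1}$, with $k\in\mathbb Z/p$. Let $\theta\in\mathbb C^\times$ satisfy $\theta^{2p}\neq1$, and put*
$$B_\theta=(1+\theta P)(1-\theta P)^{-1}.$$
*Then $(B_\theta,B_\theta^{-1})$ is a doubling pair.*

*Proof.* The matrices $1\pm\theta P$ are invertible because $\theta^{2p}\ne1$. Write $B=B_\theta$.

Let $w\neq0$ with $w^2\notin\{x_1^2,\dots,x_p^2\}$, and suppose that $B^{-1}XBXu=w^2u$. We show that $u=0$. Put $u'=w^{-1}BXu$, so that
$$Xu=wB^{-1}u',\qquad Xu'=wBu.$$
Write $u=(1-\theta P)a$ and $u'=(1+\theta P)b$. Then
$$X(1-\theta P)a=w(1-\theta P)b,\qquad X(1+\theta P)b=w(1+\theta P)a.$$
Put $r=a+b$ and $s=a-b$. Adding and subtracting the two equations gives
$$(x_k-w)r_k=\theta(x_k+w)s_{k+1},\qquad (x_k+w)s_k=\theta(x_k-w)r_{k+1}.$$
With $y_k=(x_k-w)/(x_k+w)\in\mathbb C^\times$, this reads
$$\theta\binom{r_{k+1}}{s_{k+1}}=R(y_k)\binom{r_k}{s_k},\qquad R(y)=\begin{pmatrix}0&y^{-1}\\ y&0\end{pmatrix}.$$

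Each $R(y)$ is an involution. In hyperbolic $3$-space it is a half-turn about a line perpendicular to the geodesic $(0,\infty)$. We have
$$R(y)R(y')R(y'')=R(yy''/y').$$
Since $p$ is odd, $R(y_p)\cdots R(y_1)$ is therefore an involution. By periodicity it multiplies $(r_1,s_1)^{\mathsf T}$ by $\theta^p\ne\pm1$. Hence $r_1=s_1=0$, so $r=s=0$ and $u=0$.

Thus the zero set of the polynomial $\det(z-B^{-1}XBX)\in\mathbb C[z,x_1,\dots,x_p]$ lies in that of $z\prod_k(z-x_k^2)$. This polynomial is monic in $z$, so by the Nullstellensatz it equals $z^{e_0}\prod_k(z-x_k^2)^{e_k}$ for some integers $e_k\ge 0$. Its value at $z=0$ is $(-1)^p\prod_k x_k^2$. Hence $e_0=0$ and $e_1=\dots=e_p=1$. ∎

## 3. Doubling pairs over the ground field

Let $K/F$ be as in Theorem 3. Use the embeddings $\tau:K\to\mathbb C$ as coordinates on $V\otimes_{\mathbb R}\mathbb C$. In these coordinates
$$V=\{v:\ v_{\bar\tau}=\overline{v_\tau}\text{ for all }\tau\},$$
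and elements of $K$ act by diagonal matrices.

Group the embeddings into *blocks* of size $p$ according to their restriction to $F$. A matrix commutes with $F$ exactly when it is block diagonal. We regard $K$ as a subalgebra of $\operatorname{End}_F(K)$, where it is its own centralizer.

**Lemma 6.** *There exist $B,C\in\mathrm{GL}_F(K)$ which form a doubling pair in every block, and such that $C$ does not normalize $K$.*

*Proof.* Let $M$ be the normal closure of $K/F$. Let $\tau_k:K\to M$, $k\in\mathbb Z/p$, be the $F$-embeddings. For $\sigma\in\operatorname{Gal}(M/F)$ write $\sigma\tau_k=\tau_{\sigma(k)}$.

Suppose that $A\in\operatorname{Mat}_p(M)$ satisfies
$$\sigma(A_{kl})=A_{\sigma(k)\sigma(l)}\quad\text{for all }\sigma,k,l.\tag{3}$$
By Galois theory, the formula $\tau_k(Aa)=\sum_lA_{kl}\tau_l(a)$ defines an $F$-linear endomorphism of $K$. Its blocks are images of the matrix $A$ under embeddings $M\to\mathbb C$.

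If this endomorphism is invertible and normalizes $K$, then $A$ normalizes the diagonal matrices, so $A$ is monomial. It therefore suffices to find $B,C$ satisfying (3) and the polynomial identity (1), with $C$ not monomial.

*Case $p=2$.* Write $K=F(\xi)$ with $\xi^2=d\in F$, and rescale $\xi$ so that $d\ne\pm1$. In (2) take
$$b=\frac{d-1}{d+1},\qquad c=\frac{d-1}{2\xi}.$$
Then $1-b^2=4d/(d+1)^2=(1+c^2)^{-1}$. Both matrices satisfy (3), and no entry of $C$ is zero.

*Case $p$ odd.* Label the embeddings so that $\sigma(k)=\chi(\sigma)k+t(\sigma)$, where $\chi$ is a character with values in $\{\pm1\}$. We have $(B_\theta)_{kl}=\beta_{l-k}$, with indices modulo $p$, where
$$\beta_0=\frac{1+\theta^p}{1-\theta^p},\qquad \beta_j=\frac{2\theta^j}{1-\theta^p}\quad(1\le j\le p-1).$$

If $\chi$ is trivial, take $\theta=2$ and $B=B_\theta$.

Otherwise choose $\xi\in M^\times$ with $\sigma\xi=\chi(\sigma)\xi$ for all $\sigma$. Put $\theta=(m+\xi)/(m-\xi)$, where $m\in\mathbb Z$ is chosen so that $\theta^{2p}\ne1$. If $\chi(\sigma)=1$, then $\sigma$ fixes $\xi$ and $\theta$. If $\chi(\sigma)=-1$, then $\sigma\theta=\theta^{-1}$, so $\sigma\beta_j=-\beta_{-j}$ for all $j$. Hence $B=\xi B_\theta$ satisfies (3).

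In both situations take $C=B^{-1}$. It satisfies (3), and (1) holds by Lemma 5. Since $C$ is a multiple of $B_{-\theta}$, all its off-diagonal entries are nonzero. As $p\ge3$, it is not monomial. ∎

**Example.** Let $K=\mathbb Q(a)$ with $a^3=2$. In the basis $1,a,a^2$ take $B=\operatorname{diag}(6,-1,-15)$ and $C=B^{-1}$. The entries $b_i$ of $B$ satisfy $(\sum b_i)(\sum b_i^{-1})=9$. If $X$ is multiplication by $r+sa+ta^2\neq0$, then
$$\operatorname{tr}(B^{-1}XBX)=3r^2+2st\sum_{i\ne j}b_j/b_i=3r^2+12st=\operatorname{tr}X^2 .$$
The same computation applies to $X^{-1}$, and the determinants agree. So $B^{-1}XBX$ and $X^2$ have the same characteristic polynomial.

## 4. Uniformly bounded conjugating matrices

The next lemma plays the role of a closing lemma. It does not require the $|x_i|$ to be distinct, which is essential for complex cubic fields.

**Lemma 7.** *Let $(B,C)$ be a doubling pair and let $\eta>0$. There is a constant $\kappa=\kappa(B,C,\eta)$ with the following property. Let $X=\operatorname{diag}(x_1,\dots,x_p)$ be invertible, with*
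$$|x_i^2-x_j^2|\ge\eta\max(|x_i|,|x_j|)^2\qquad(i\ne j).\tag{4}$$
*Then*
$$H=\begin{pmatrix}0&CX\\ BX&0\end{pmatrix}$$
*has the $2p$ simple eigenvalues $\pm x_i$. Let $(q_i,q_i')$ be any left eigenvector of norm one for $x_i$. Let $Q$ and $Q'$ be the matrices with rows $q_i$ and $q_i'$. Then*
$$XQ=Q'BX,\qquad XQ'=QCX,\qquad \|Q^{\pm1}\|,\ \|Q'^{\pm1}\|\le\kappa.\tag{5}$$

*Proof.* We have $\det(w-H)=\det(w^2-CXBX)=\prod_i(w^2-x_i^2)$. This gives the eigenvalues. The two identities in (5) are the eigenvector equations.

The spectral projection for $\lambda=\pm x_i$ is
$$\Pi_\lambda=\frac{\operatorname{adj}(\lambda-H)}{2\lambda\prod_{j\ne i}(x_i^2-x_j^2)}.$$
Each entry of $\operatorname{adj}(w-H)$ is a homogeneous polynomial of degree $2p-1$ in $w,x_1,\dots,x_p$, with coefficients depending only on $B$ and $C$. Its degree in each $x_j$ is at most $2$, because $x_j$ occurs in only two columns of $H$.

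At $w=\lambda$, each monomial therefore has the form $\pm x_i^{2p-1}\prod_{j\ne i}(x_j/x_i)^{d_j}$ with $0\le d_j\le2$. Its modulus is at most
$$|x_i|\prod_{j\ne i}\max(|x_i|,|x_j|)^2 .$$
By (4), $\|\Pi_\lambda\|\ll_{B,C}\eta^{1-p}$.

The vector $(q_i,-q_i')$ is a left eigenvector for $-x_i$. So the rows of
$$Z=\begin{pmatrix}Q&Q'\\ Q&-Q'\end{pmatrix}=\begin{pmatrix}I&I\\ I&-I\end{pmatrix}\begin{pmatrix}Q&0\\0&Q'\end{pmatrix}$$
form a basis of left eigenvectors of norm one. If $\ell$ is the row for $\lambda$ and $v$ is the corresponding column of $Z^{-1}$, then $\Pi_\lambda=v\ell$. Hence $\|v\|=\|\Pi_\lambda\|$. Thus $Z^{\pm1}$ are bounded, and so are $Q^{\pm1}$ and $Q'^{\pm1}$. ∎

## 5. Proof of Theorem 3

Fix $B,C$ as in Lemma 6. In this section, "bounded" means bounded independently of $n$. Since $p$ is prime and no positive power of $\varepsilon$ lies in $F$,
$$F(\varepsilon^h)=K\qquad\text{for every integer }h\ne0.\tag{6}$$

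**Step 1: two fixed lattices.** Taking $X=I$ in (1) shows that $CB$ is unipotent. So there is a full lattice $\Lambda\subset K$ with $CB\Lambda=\Lambda$, for example $\mathbb Z[CB]\,\mathcal O_K$. Put $\Lambda'=B\Lambda$, so that $C\Lambda'=\Lambda$.

The unit group of any order has finite index in $\mathcal O_K^\times$. Hence there is $n_0\ge1$ with $U^{n_0}\Lambda=\Lambda$ and $U^{n_0}\Lambda'=\Lambda'$. In particular, the set
$$\mathcal S=\{U^j\Lambda,\ U^j\Lambda':j\in\mathbb Z\}$$
is finite.

**Step 2: the choice of $n$.** Consider the finitely many ratios $\zeta=\tau(\varepsilon)/\tau'(\varepsilon)$, where $\tau\ne\tau'$ lie in the same block. By (6), none is a root of unity.

Take $X=U^n$. If $|\zeta|\neq1$, the corresponding inequality (4) holds for all large $n$ and all $\eta\le\frac12$. If $|\zeta|=1$, the inequality says $|\zeta^{2n}-1|\ge\eta$. By equidistribution of irrational rotations, the proportion of $n\in n_0\mathbb N$ violating it tends to $0$ with $\eta$.

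So we can fix $\eta>0$ and a set $\mathcal N\subset n_0\mathbb N$ of positive lower density such that, for $n\in\mathcal N$, the matrix $U^n$ satisfies (4) in every block.

**Step 3: the periodic lattice.** Let $n\in\mathcal N$, and apply Lemma 7 in every block. This gives block diagonal matrices $Q,Q'$, bounded together with their inverses, such that
$$U^nQ=Q'BU^n,\qquad U^nQ'=QCU^n.\tag{7}$$

We can choose $Q$ and $Q'$ to preserve $V$. To see this, define $(q^*)_\tau=\overline{q_{\bar\tau}}$ for a row vector $q$. The map $(q,q')\mapsto(q^*,q'^*)$ is an antilinear isometric involution. Since $B,C,U$ preserve $V$, it carries the eigenline used for row $\tau$ to the eigenline used for row $\bar\tau$. So we may choose the unit eigenvectors with $q_{\bar\tau}=q_\tau^*$ and $q'_{\bar\tau}=(q'_\tau)^*$. For real $\tau$, this only requires multiplying by a suitable scalar of modulus one. With this choice $Q,Q'\in\mathrm{GL}(V)$.

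Put $L_n=Q\Lambda$. By (7) and Step 1,
$$U^nL_n=Q'\Lambda',\qquad U^{2n}L_n=QC\Lambda'=L_n.$$
We also record that
$$Q^{-1}U^{2n}Q=CU^nBU^n.\tag{8}$$

**Step 4: the whole orbit is bounded.** For $0\le j\le n$ put $Q_j=U^jQU^{-j}$ and $Q_j'=U^jQ'U^{-j}$. Since $U$ is diagonal, the modulus of each entry of $Q_j$ or $Q_j'$ is a monotone function of $j$. The values at the endpoints,
$$Q_0=Q,\qquad Q_n=Q'B,\qquad Q'_0=Q',\qquad Q'_n=QC,$$
are bounded. Also $\det Q_j=\det Q$ and $\det Q'_j=\det Q'$, which are bounded away from zero.

Hence all $Q_j,Q_j'$ lie in a compact set $\mathcal K\subset\mathrm{GL}(V)$ independent of $n$. The orbit of $L_n$ consists of the lattices
$$U^jL_n=Q_j\,U^j\Lambda,\qquad U^{n+j}L_n=Q'_j\,U^j\Lambda'\qquad(0\le j\le n).$$
All of them lie in the compact set $\mathcal K\cdot\mathcal S$.

**Step 5: the least period.** Let $k$ be the least period of $L_n$. Since $|\det U|=1$, it is also the least period of $L_n$ up to scaling. It divides $2n$.

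Suppose that $k\notin\{n,2n\}$, so that $k\le2n/3$. We show that this can happen for only finitely many $n\in\mathcal N$.

The map $\gamma=Q^{-1}U^kQ$ is block diagonal and satisfies $\gamma\Lambda=\Lambda$. So $\gamma\in\mathrm{GL}_F(K)$. Put $G=\gamma U^{-k}$. For $0\le j\le n/3$, the map
$$U^jGU^{-j}=Q_j^{-1}Q_{j+k}$$
is bounded, and it carries $U^{j+k}\Lambda\in\mathcal S$ onto $U^j\Lambda\in\mathcal S$. Such maps form a finite set independent of $n$.

If $n$ is large, two of these maps coincide. Then $G$ commutes with $U^h$ for some $h\geq1$. By (6), $G$ centralizes $K$. So $G\in K$, and hence $\gamma\in K$.

In each block, $\gamma$ is conjugate to $U^k$, which is not scalar there. Thus $\gamma\notin F$, and $F(\gamma)=K$. By (8), $CU^nBU^n$ commutes with $\gamma$, so it lies in $K$. Therefore
$$CU^nB\in K^\times .$$

If this held for two values $n\neq n'$, then $CU^{n-n'}C^{-1}\in K$. By (6), $C$ would normalize $K$, contrary to Lemma 6. So $k\in\{n,2n\}$ for all but finitely many $n\in\mathcal N$.

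Finally, the closure of the union of the orbits of the $L_n$ is compact and $U$-invariant. This proves Theorem 3. ∎

## 6. Consequences

Suppose that $U\in\mathrm{GL}_N(\mathbb Z)$ has irreducible characteristic polynomial, with root $\varepsilon$. Then $\varepsilon$ is a unit of $K=\mathbb Q(\varepsilon)$, and $U$ is linearly conjugate to multiplication by $\varepsilon$ on $K\otimes\mathbb R$. Property (P) is invariant under linear conjugacy.

**Proof of Theorem 1.** Apply Theorem 3 with $F=\mathbb Q$ and $p=3$. A positive power of $\varepsilon$ lying in $\mathbb Q$ would equal $\pm1$, and then $U$ would have finite order. ∎

McMullen's reversible case follows in the same way, with $p=2$ and $F$ the fixed field of $\varepsilon\mapsto\varepsilon^{-1}$.

**Proof of Theorem 2.** Let $\varepsilon>1$ be a unit of $K$, and take $F=\mathbb Q$. Here $V=\mathbb R\times\mathbb C$, with norm form $\mathrm N(u,z)=u|z|^2$. The map $U$ multiplies $|u|$ by $\varepsilon$ and $|z|$ by $\varepsilon^{-1/2}$. Let $L=L_n$ with $n\in\mathcal N$ large. Implied constants below are independent of $n$.

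The $\mathbb Q$-span of $L$ is stable under $\mathbb Q(\varepsilon^{2n})=K$. So it equals $tK$ for some $t\in V$, and $t$ is invertible because $L$ spans $V$. Put $J_n=t^{-1}L\subset K$.

Every nonzero $v\in L$ thus has both coordinates nonzero. Choose $j$ so that $U^jv=(u,z)$ satisfies $1\le|u|/|z|<\varepsilon^{3/2}$. Since $U^jL$ lies in a fixed compact set,
$$|\mathrm N(v)|=|u||z|^2\gg\|U^jv\|^3\gg1 .\tag{9}$$
The covolume of $L$ is bounded. Multiplication by $t$ scales norms and covolumes by the same factor, so $\delta(J_n)\gg1$.

The least $k\geq1$ with $\varepsilon^kJ_n=J_n$ depends only on the ideal class, and it equals $n$ or $2n$. So each class arises from at most two values of $n$. The multiplier ring of $J_n$ contains $\mathbb Z[\varepsilon^{2n}]$, so its discriminant has absolute value at most $e^{O(n)}$. Since $\mathcal N$ has positive lower density, part 1 follows.

For part 2, write $L=g\mathbb Z^3$ with $g^{\pm1}$ bounded. The matrix $A=g^{-1}Ug$ is rational. After permuting the basis, its real eigenline $g^{-1}(\mathbb R\times0)$ is spanned by $\omega=(1,\alpha,\beta)^{\mathsf T}$ with $|\alpha|,|\beta|\le1$.

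From $A\omega=\varepsilon\omega$ we see that $1,\alpha,\beta$ is a basis of $K$. Moreover $A^k$ is integral exactly when $\varepsilon^k$ preserves $\mathbb Z+\mathbb Z\alpha+\mathbb Z\beta$. The least such $k\geq1$ is therefore $n$ or $2n$. It depends only on the $\mathrm{GL}_3(\mathbb Z)$-orbit of $(1:\alpha:\beta)$, so infinitely many orbits occur.

Now let $q\ge1$. Let $p_1,p_2$ be integers nearest to $q\alpha,q\beta$, and put $e=\max(|q\alpha-p_1|,|q\beta-p_2|)$. The vector $g(q,p_1,p_2)^{\mathsf T}=(u,z)\in L$ satisfies $|u|\ll q$ and $|z|\ll e$. By (9), $qe^2\gg1$. ∎

**Proof of Corollary 4.** The hypothesis on the roots gives $\mathbb Q(\varepsilon^k)=K$ for all $k\ge1$. So no positive power of $\varepsilon$ lies in a proper subfield of $K$, and we only need to find $F$.

In case (a), take the given subfield. In case (b), take the fixed field of an automorphism of prime order.

In case (c), either $K/\mathbb Q$ is Galois and (b) applies, or $K$ is the fixed field of a reflection $s$. In the latter case, let $F$ be the fixed field of the group generated by $s$ and a rotation of prime order.

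For the last assertion, let $M$ be the splitting field of $f$. The elements of prime order in $\operatorname{Gal}(M/\mathbb Q)$ generate a nontrivial normal subgroup. The group $\operatorname{Gal}(M/K)$ contains no such subgroup. So some $\sigma$ of prime order does not fix $K$ pointwise, and it therefore fixes no positive power of $\varepsilon$. Apply Theorem 3 to $M/M^{\sigma}$. Multiplication by $\varepsilon$ on $M$ is conjugate to $U^{\oplus r}$. ∎

## 7. A conditional complement in dimension two

McMullen's Arithmetic Chaos Conjecture, in the form of [BK, §1.2], predicts that every real quadratic field contains exponentially many periodic continued fractions with absolutely bounded partial quotients. We count periods of length at most $\ell$, since odd periods need not occur. Consider the following statement.

**(Z)** *There are constants $A$ and $p_0$ such that, for every integer $q>1$ with no prime factor below $p_0$, at least $q^{1/2}$ reduced fractions $a/q\in(0,1)$ have all partial quotients at most $A$.*

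Statement (Z) is contained in Theorem 8 of Shkredov's preprint [Sh]. I have not verified that proof, so I treat (Z) as a hypothesis.

**Proposition 8.** *Assume (Z). There is an absolute $c>0$ such that, for $\ell\geq\ell_0(K)$, every real quadratic field $K$ contains at least $e^{c\ell}$ purely periodic continued fractions with period at most $\ell$ and partial quotients at most $A+1$.*

The proof uses Mercat's doubling of a finite continued fraction [Me]. The only addition is a choice of denominators to which (Z) applies.

*Proof.* Write $K=\mathbb Q(\sqrt d)$, and take $u=x+y\sqrt d>1$ with $x,y\in\mathbb Z$ and $x^2-dy^2=1$. The integers $q_k=\frac12(u^{2^k}+u^{-2^k})$ satisfy $q_{k+1}=2q_k^2-1$, so they are pairwise coprime. Hence (Z) applies to $q=q_k$ for all large $k$.

Replace $a$ by $q-a$ when $a>q/2$. We obtain at least $\frac12q^{1/2}$ expansions $a/q=[0;a_1,\dots,a_s]$ with $a_1,a_s\ge2$, all $a_i\le A+1$, and $2\le s\ll\log q$. Put
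$$M_a=\begin{pmatrix}a&1\\1&0\end{pmatrix},\qquad E=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad S=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad G=M_{a_1}\cdots M_{a_s},$$
and
$$W=(2E+S)\,G\,\big(2E+(-1)^sS\big)\,G^{\mathsf T}.$$
Since $G_{11}=q$ and $GSG^{\mathsf T}=(-1)^sS$, we have $\operatorname{tr}W=4q^2-2=2q_{k+1}$. Also $\det W=1$, so the eigenvalues of $W$ generate $K$.

The identities $(2E+S)M_a=M_1M_1M_{a-1}$ and $M_a(2E-S)=M_{a-1}M_1M_1$ show that $W$ is the matrix of the word
$$(1,1,a_1-1,a_2,\dots,a_{s-1},\,b,1,1,b',\,a_{s-1},\dots,a_1),\qquad\{b,b'\}=\{a_s,a_s-1\}.$$
The continued fraction with this period therefore lies in $K$.

The word determines $a/q$. Two words giving the same number are powers of a common word, so they coincide if their traces are equal. We thus obtain $\frac12q_k^{1/2}$ distinct numbers with period $O(\log q_k)$. Since $\log q_{k+1}\le3\log q_k$, the proposition follows. ∎
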